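# Universality of cutoff for weakly driven lattice gases on a segment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Kawasaki dynamics of $k\sim\alpha N$ particles on a segment of length $N$, pushed to the right by a bias $b_N$. The interaction and the positive reversible jump rates are arbitrary, provided that they have finite range. We prove that if $b_N\to0$, however slowly, and $Nb_N\gg(\log N)^4$, then the total-variation distance to equilibrium has a cutoff at time $T_\alpha N/b_N$. The constant $T_\alpha$ is the time at which the solution of a Hamilton–Jacobi equation, whose Hamiltonian is the Green–Kubo mobility, reaches its equilibrium. Labbé and Lacoin obtained such a result for simple exclusion, using monotonicity and exact eigenfunctions. Our proof uses neither, and needs no gradient condition and no concavity of the mobility.

## 1. Introduction

A lattice gas is a system of particles which hop between neighbouring sites, with at most one particle per site, at rates that depend on the surrounding particles. Adding a field that favours one direction gives the driven lattice gases of Katz, Lebowitz and Spohn [KLS]. On a closed segment the field packs the particles against a wall. We ask how long the law of the system takes to reach equilibrium in total variation.

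For the simple exclusion process the answer is known in detail. Without bias the mixing time has order $N^2\log N$ [Wil], and there is cutoff [Lac]. With a fixed bias it has order $N$ [BBHM], there is cutoff [LL19], and the profile is known [BN]. For a vanishing bias $b_N$, Levin and Peres [LP] found the order of the mixing time, and Labbé and Lacoin [LL20] proved cutoff on both sides of the threshold $(\log N)/N$. Above this threshold, they showed that the chain mixes exactly when its density profile reaches macroscopic equilibrium.

That last statement makes sense for any lattice gas. Its proof, however, rests on two special features of simple exclusion: an order-preserving coupling, and explicit eigenfunctions given by a discrete Hopf–Cole transform. An arbitrarily small change in the rates can destroy both. Recent universality results for cutoff [HKS, TY] allow general graphs or conductances, but concern symmetric dynamics in which particles interact by exclusion only.

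Here we prove the statement for every finite-range lattice gas in one dimension, for all vanishing biases much larger than $(\log N)^4/N$. To our knowledge, cutoff had not been established for a driven lattice gas without monotonicity. There are three difficulties.

- **(A) The macroscopic evolution.** For general rates, the hydrodynamic limit is available when $b_N\asymp1/N$ [FUY, VY, BFG]. For larger biases shocks appear. The classical methods then require attractiveness [Rez], or require special rates and $b_N\ll N^{-1/2}$ [Fr04, FT]. For general rates, even the stationary measures of the driven dynamics on $\mathbb Z$ are unknown.
- **(B) The last particles.** A hydrodynamic limit ignores $o(N)$ particles, and a single late particle prevents mixing. Without a coupling, we cannot compare the leftmost particle with an auxiliary system.
- **(C) Microscopic equilibrium.** Once all particles are in place, we have no contracting observable with which to conclude.

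For (A) and (B) we use a local bound on the Fisher information of time-averaged laws. The bound is proportional to the probability that the height function visits a given region, so it remains useful when this probability is exponentially small. It allows us to treat steep exponentials of the height as approximate Hopf–Cole transforms. For (C) we localize the system on smaller and smaller segments and then prove a logarithmic Sobolev inequality.

Several ingredients are borrowed. Local entropy estimates go back to Fritz [Fr90], and the exponential transform to Gärtner [Gär]. We use Varadhan's non-gradient method in the form given in [VY]. Passing to viscosity solutions through exponential moments and half-relaxed limits is in the spirit of [BP, FK]. Particle spacings were used to describe the equilibrium in [LL20].

## 2. Model and results

### 2.1. Mixing time for driven lattice gases

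For $\eta\in\{0,1\}^{\mathbb Z}$, let $\eta^x$ be obtained by exchanging $\eta(x)$ and $\eta(x+1)$. Set
$$\nabla_xg(\eta)=g(\eta^x)-g(\eta),\qquad a_x=\eta(x)-\eta(x+1).$$
A function is *local* if it depends on finitely many sites. For a local $g$ we write $g_x(\eta)=g(\eta(x+\cdot))$ and $\Gamma_g=\sum_xg_x$. This sum is formal, but $\nabla_x\Gamma_g$ is well defined.

A lattice gas is given by a local function $V$, with energy $U=\Gamma_V$, and a local function $c>0$ satisfying detailed balance:
$$c(\eta^0)\,e^{-\nabla_0U(\eta)}=c(\eta).$$
Subtracting an affine function of $\eta(0)$, we assume that $V$ vanishes on the empty and on the full configuration.

Let $\Omega_{N,k}$ be the set of configurations with $k$ particles in $\{1,\dots,N\}$, extended by $0$ on the left and by $1$ on the right. The particle positions are $\xi_1<\dots<\xi_k$. For $b\in(0,1)$ we consider the chain $(\eta_t)$ with generator
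$$\mathcal Lg=\frac12\sum_{x=1}^{N-1}c_x\,(1+ba_x)\,\nabla_xg .$$
It is irreducible, and reversible for
$$\pi(\eta)\propto e^{-U(\eta)}\lambda^{\xi_1+\dots+\xi_k},\qquad\lambda=\frac{1+b}{1-b}.$$
We write $P_t$ for its semigroup and set
$$T^{N,k,b}_{\rm mix}(\varepsilon)=\inf\Big\{t:\max_\eta\|P_t(\eta,\cdot)-\pi\|_{TV}\le\varepsilon\Big\}.$$
Simple exclusion is the case $V=0$, $c=1$. At non-trivial density the following is known.

**Theorem A** ([LL20, Theorem 1]). *Let $V=0$ and $c=1$. If $k_N/N\to\alpha\in(0,1)$, $b_N\to0$ and $Nb_N/\log N\to\infty$, then for every $\varepsilon\in(0,1)$,*
$$b_NT_{\rm mix}^{N,k_N,b_N}(\varepsilon)/N\to(\sqrt\alpha+\sqrt{1-\alpha})^2 .$$

### 2.2. Results

Let $\nu_r$ be the translation-invariant Gibbs measure for $U$ with density $r\in[0,1]$. The *mobility* is given by the variational form of the Green–Kubo formula [Spo]:
$$\sigma(r)=\frac12\inf_{F\text{ local}}\nu_r\big[c\,(a_0+\nabla_0\Gamma_F)^2\big].$$
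We extend it by $0$ outside $[0,1]$. Let $u^\wedge$ be the viscosity solution of
$$\partial_tu+\sigma(\partial_xu)=0\ \text{ on }(0,\infty)\times(0,1),\qquad u(t,0)=0,\quad u(t,1)=\alpha,\tag{1}$$
with initial condition $\min(x,\alpha)$. Here $u(t,x)$ represents the mass to the left of $x$. The time of macroscopic equilibrium is
$$T_\alpha=\inf\{t:u^\wedge(t,1-\alpha)=0\}\in(0,\infty).$$

**Theorem 1.** *Consider any lattice gas $(V,c)$. Assume that $k_N/N\to\alpha\in(0,1)$ and that*
$$b_N\to0,\qquad\frac{Nb_N}{(\log N)^4}\to\infty.\tag{2}$$
*Then for every $\varepsilon\in(0,1)$,*
$$\lim_{N\to\infty}\frac{b_N\,T_{\rm mix}^{N,k_N,b_N}(\varepsilon)}{N}=T_\alpha .$$
*If $\sigma$ is concave on $[0,1]$, then*
$$T_\alpha=\inf_{0<r<1}\frac{\alpha(1-r)+(1-\alpha)r}{\sigma(r)}.\tag{3}$$

For $\sigma(r)=r(1-r)$, formula (3) gives the constant of Theorem A. The mobility need not be concave: $V=0$ and $c=1+\eta(-1)+\eta(2)$ give $\sigma(r)=r(1-r)(1+2r)$.

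Since $b_N$ may vanish arbitrarily slowly, a diagonal argument gives a statement for fixed bias.

**Corollary 2.** *If $k_N/N\to\alpha\in(0,1)$, then for every $\varepsilon\in(0,1)$,*
$$\lim_{b\to0}\limsup_{N\to\infty}\big|b\,T_{\rm mix}^{N,k_N,b}(\varepsilon)/N-T_\alpha\big|=0 .$$

**Remark 3.** We do not prove cutoff at a fixed bias, and we do not treat $\alpha\in\{0,1\}$. We expect that $(\log N)^4$ can be replaced by $\log N$ in (2). The extra logarithms are used only in Section 6.3.

### 2.3. Organization of the paper

Section 3 collects facts on the mobility and on equation (1). Section 4 contains the two estimates on time-averaged laws on which the rest depends. In Section 5 we obtain the hydrodynamic limit and the lower bound. Section 6 proves the upper bound.

We drop the index $N$ from $b_N$ and $k_N$. Unless stated otherwise, $C$ is a constant depending only on $(V,c)$. We fix an integer $R$ such that $V$, $c$ and $\nabla_0U$ depend only on sites in $(-R/4,R/4)$.

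## 3. Preliminaries and technical estimates

### 3.1. Heights and Gibbs measures

The height function is $H(x)=\sum_{y\le x}\eta(y)$. An exchange at $x$ changes only $H(x)$, and $\nabla_xH(x)=-a_x$. It leaves
$$m_x=\tfrac12\big(H(x-1)+H(x+1)\big)$$
unchanged. When $a_x\ne0$, $m_x$ is the midpoint of the old and new values of $H(x)$.

A function $\phi$ is *odd at $x$* if $\phi(\eta^x)e^{-\nabla_xU}=-\phi(\eta)$. Examples are $c_xa_x$ and $c_x\nabla_xg$. Multiplying by a function invariant under the exchange at $x$ preserves oddness, and odd functions have mean zero under $\nu_r$.

We use the following standard properties of one-dimensional Gibbs measures. The map $r\mapsto\nu_r$ is weakly continuous, and $\nu_r$ is exponentially mixing, uniformly in $r$. Given all other sites, a site is occupied with probability of order $r$ and empty with probability of order $1-r$. If $\mu$ is the chemical potential of $\nu_r$, then $\partial_\mu\nu_r[g]=\sum_y\mathrm{Cov}(g,\eta(y))$. We also use two published results.

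- **Canonical Gibbs measures** [Geo]. A translation-invariant probability measure under which every local function that is odd at $0$ has mean zero is a mixture of the $\nu_r$.
- **Closed forms** [VY]. Let $0<r<1$ and $\omega\in L^2(\nu_r)$. Suppose that $\sum_i\omega_{x_i}(\eta^{(i)})=0$ almost surely along every closed path $\eta^{(i+1)}=(\eta^{(i)})^{x_i}$. Then $\omega$ is an $L^2(\nu_r)$ limit of functions $\beta a_0+\nabla_0\Gamma_F$, with $\beta\in\mathbb R$ and $F$ local. The mixing assumption of [VY] always holds in dimension one.

### 3.2. The mobility and gradient currents

A *flow* is a function $\phi$ which is odd at $0$ and has the form $G_0-G_1$ with $G$ local. Let $v$ be the value of $c$ when there is a single particle, located at $0$ or at $1$. The two values agree by detailed balance.

**Lemma 4.**

(i) *The function $\sigma$ is continuous, $\sigma(r)\asymp r(1-r)$, and $\sigma(r)\sim vr$ as $r\to0$.*

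(ii) *There is a flow $G^*_0-G^*_1$ with $C^{-1}\eta(0)\le G^*\le C\eta(0)$, such that $G^*=v$ when $0$ is the only occupied site.*

(iii) *There is a continuous, strictly increasing function $d$ on $[0,1]$, with $0\le d(r)\le Cr$, having the following property. For every $\varepsilon>0$ there are a local $F$ and a flow $\phi=G_0-G_1$ such that, with $J=c(a_0+\nabla_0\Gamma_F)$ and for all $r\in[0,1]$,*
$$\nu_r[(J-\phi)^2]\le\varepsilon^2,\qquad\big|\tfrac12\nu_r[Ja_0]-\sigma(r)\big|\le\varepsilon,\qquad|\nu_r[G]-d(r)|\le\varepsilon,$$
*and $\nu_r[G\,\eta(\pm1)]=r\,\nu_r[G]$.*

The existence of a gradient dynamics for every one-dimensional Gibbs measure is due to Nagahata [Nag]. Our construction uses the deletion form of Widom's identity [Wid]. A dual formula similar to (6) below appears in [Sha].

*Proof. Step 1: flows.* Let $\phi=G_0-G_1$ be a flow. For $y\notin\{0,1\}$ the function $\phi\,\eta(y)$ is odd, so $\mathrm{Cov}(G,\eta(y))=\mathrm{Cov}(G,\eta(y-1))$. By mixing, $\mathrm{Cov}(G,\eta(y))=0$ for all $y\neq0$. This proves the last identity in (iii). Since $\phi\,(\eta(0)+\eta(1))$ is also odd,
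$$\sigma_\phi(r):=\tfrac12\nu_r[\phi a_0]=\mathrm{Cov}(G,\eta(0))=\partial_\mu\nu_r[G].\tag{4}$$

Suppose that $G'_0-G'_1=\sum_i\phi^i$, where $\phi^i$ is local and odd at $x_i$. Then $\sum_i\phi^i_{-x_i}$ is a flow, whose function $G$ can be chosen with the same mean as $G'$. We apply this in two ways.

First, let $w_0,\dots,w_n=w_0$ be a closed path of configurations on a finite interval $I$, whose exchanges $x_i$ are at distance at least $R$ from the ends. Let $U_I$ be the sum of the $V_y$ supported in $I$. Take
$$\phi^i=e^{U_I}(\mathbf 1_{w_i}-\mathbf 1_{w_{i+1}}),\qquad G'=0.$$
We call the resulting flow a *cycle*, and write $\mathcal C$ for the linear span of the cycles.

Second, for $j\ge1$ let
$$G^{(j)}=\eta(0)\cdots\eta(j-1)\,e^{U(\eta)-U(\eta')},$$
where $\eta'$ is obtained by deleting the sites $0,\dots,j-1$ and closing the gap. This is a local function. Let $\mathbf 1_i$ indicate that $i$ is the only empty site in $[0,j]$. On these events, let $K=e^{U(\eta)-U(\eta'')}$, where $\eta''$ is obtained by deleting the $j$ occupied sites of $[0,j]$. Then
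$$G^{(j)}_0-G^{(j)}_1=\sum_{i=0}^{j-1}K(\mathbf 1_{i+1}-\mathbf 1_i).$$
The $i$-th term is odd at $i$, because $\eta''$ does not depend on the position of the empty site. Comparing partition functions of boxes whose lengths differ by $j$ gives $\nu_r[G^{(j)}]=\Theta(r)^j$, where $\Theta=e^{\mu-\mathrm{pressure}}$.

For $j=1$ the flow is $Ka_0$, and a multiple of $G^{(1)}$ satisfies (ii). Write $\sigma_1=\frac12\nu_r[Ka_0^2]\asymp r(1-r)$. By (4), $\Theta$ is strictly increasing. It is continuous and satisfies $\Theta(r)\le Cr$. For every polynomial $q$ with $q(0)=0$ we have obtained a flow with
$$\nu_r[G]=q(\Theta),\qquad\sigma_\phi=q'(\Theta)\,\sigma_1 .\tag{5}$$

*Step 2: orthogonal decomposition.* Fix $r\in(0,1)$. Equip the square-integrable functions that are odd at $0$ with the scalar product $\nu_r[\phi\psi/c]$. Let $\mathcal X=\{c\nabla_0\Gamma_F:F\text{ local}\}$.

Every flow is orthogonal to $\mathcal X$, because
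$$\nu_r[\phi\nabla_0\Gamma_F]=-2\lim_n\sum_{|y|\le n}\nu_r[\phi F_y]$$
and the sum telescopes. By (4), $ca_0$ is orthogonal to $\mathcal C$. The scalar product of $c\,\omega$ with a cycle equals
$$2\nu_r\Big[e^{U_I}\mathbf 1_{w_0}\sum_i\omega_{x_i}(\eta^{(i)})\Big],$$
where $\eta^{(i)}$ is $\eta$ with $w_0$ replaced by $w_i$. So if $c\,\omega\perp\mathcal C$, then $\omega$ is closed.

By [VY], the space is therefore the orthogonal sum $\overline{\mathcal C}\oplus\overline{\mathcal X}\oplus\mathbb R\psi_r$, where $\psi_r$ is the projection of $ca_0$ on $\mathcal X^\perp$. We have $\|\psi_r\|^2=2\sigma(r)$, and the scalar product of $\psi_r$ with a flow $\phi$ is $2\sigma_\phi(r)$. As $\sigma_1>0$, the closure of the flows is $\overline{\mathcal C}\oplus\mathbb R\psi_r$. Hence
$$2\sigma=\sup_{\phi\text{ flow}}\big(4\sigma_\phi-\|\phi\|^2\big),\qquad\mathrm{dist}(ca_0-\phi,\ \mathcal C+\mathcal X)=\sqrt{2/\sigma}\,|\sigma-\sigma_\phi|.\tag{6}$$
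Thus $\sigma$ is both an infimum and a supremum of continuous functions, and is continuous on $(0,1)$. Moreover
$$2\sigma_1^2/\|Ka_0\|^2\le\sigma\le\tfrac12\nu_r[ca_0^2].$$
As $r\to0$, a particle is isolated with probability tending to one, so both bounds are equivalent to $vr$. The same reasoning applies to empty sites as $r\to1$. This proves (i), and shows that $\sigma/\sigma_1$ extends to a positive continuous function on $[0,1]$.

*Step 3: uniformity in $r$.* Set $d(r)=\int_0^r(\sigma/\sigma_1)\,\mathrm d\Theta$. By Weierstrass' theorem, choose $q$ in (5) with $|q'(\Theta)-\sigma/\sigma_1|\le\varepsilon$, and let $\phi$ be the corresponding flow.

By (6), for each $r$ there are a local $F^r$ and $\phi^r\in\mathcal C$ such that $c(a_0+\nabla_0\Gamma_{F^r})-\phi-\phi^r$ has norm less than $C\varepsilon$ in $L^2(\nu_r)$. This is trivial for $r\in\{0,1\}$. The bound persists on a neighbourhood of $r$. Take a finite subcover, with pairs $(F^{r_i},\phi^{r_i})$, and a subordinate smooth partition of unity $(\beta_i)$.

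Let $\hat r$ be the empirical density in $[n,2n]$, and put $F=\sum_i\beta_i(\hat r)F^{r_i}$. Likewise, multiply the functions defining each cycle of $\phi^{r_i}$ by $\beta_i(\hat r)$ before translating them, and sum over $i$. For large $n$ this gives an element $\phi'\in\mathcal C$.

The exchange at $0$ changes only two translates of $\hat r$, each by $O(1/n)$. By the law of large numbers, $\nabla_0\Gamma_F$ and $\phi'$ therefore approach $\sum_i\beta_i(r)\nabla_0\Gamma_{F^{r_i}}$ and $\sum_i\beta_i(r)\phi^{r_i}$ in $L^2(\nu_r)$ as $n\to\infty$, uniformly in $r$. Adding $\phi'$ to $\phi$ changes neither $\nu_r[G]$ nor $\sigma_\phi$. So $F$ and $\phi+\phi'$ satisfy (iii) with $C\varepsilon$ in place of $\varepsilon$. $\square$

### 3.3. The macroscopic equation

Since $\sigma$ is continuous, the comparison principle holds for (1): an upper semicontinuous subsolution lies below a lower semicontinuous supersolution if it does so on the parabolic boundary [CIL].

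Let $u_0$ be non-decreasing and $1$-Lipschitz, with $u_0(0)=0$ and $u_0(1)=\alpha$. Put $\vee(x)=(x-1+\alpha)_+$. Then $u_0$ is a supersolution and $\max(\vee,u_0-t\max\sigma)$ is a subsolution. Perron's method gives a unique continuous solution $u$ starting from $u_0$. Comparison with translates shows that $u$ is non-increasing in $t$, and non-decreasing and $1$-Lipschitz in $x$. Also $\vee\le u\le u^\wedge$.

**Lemma 5.** *We have $0<T_\alpha<\infty$, and (3) holds if $\sigma$ is concave. In all cases $vT_\alpha\ge1-\alpha$, and $u^\wedge(t,x)=0$ whenever $t\le T_\alpha$ and $0\le x\le1-\alpha-v(T_\alpha-t)$.*

*Proof.* If $\sigma$ is concave, consider
$$\max\Big(\vee(x),\ \min_{r\in[0,1]}\big[\alpha+r(x-\alpha)-t\sigma(r)\big]\Big).$$
The minimum is Hopf's solution on the line. The displayed function is thus a maximum of solutions, hence a subsolution. It solves the equation almost everywhere, so by concavity it is also a supersolution. It has the right boundary values, so it equals $u^\wedge$, and (3) follows. In general, comparison with the mobility $C^{-1}r(1-r)$ gives $T_\alpha<\infty$, and continuity gives $T_\alpha>0$.

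Suppose that $u^\wedge(t,x)>0$, and let $v_1>v$. Take a smooth non-decreasing function $\beta$, bounded with bounded derivative, which vanishes exactly on $(-\infty,0]$. By Lemma 4(i), for small $\varepsilon$ the function
$$(s,y)\mapsto\varepsilon\beta\big(y-x-v_1(s-t)\big)$$
is a subsolution. It lies below $u^\wedge$ at time $t$ and on the lateral boundary. Hence $u^\wedge(s,y)>0$ for $s\ge t$ and $y>x+v(s-t)$. The remaining claims follow by taking $(s,y)=(T_\alpha,1-\alpha)$. $\square$

The map $\eta\mapsto1-\eta(N+1-\cdot)$ transforms our chain into another driven lattice gas, with the same bias, density $1-\alpha$ and mobility $\sigma(1-r)$. It preserves $T_\alpha$. We use this symmetry to transfer statements about particles to empty sites.

## 4. Estimates for time-averaged laws

An *occupation measure of rate $\gamma$* is a measure
$$f=\int_0^\infty w(t)P_t(\eta_0,\cdot)\,\mathrm dt,$$
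where $w>0$ is integrable and $\log w$ is $\gamma$-Lipschitz. We write $\langle\Phi\rangle=\sum_\eta f(\eta)\Phi(\eta)$. Integration by parts gives
$$\langle\mathcal L\Phi\rangle=-w(0)\Phi(\eta_0)-\int_0^\infty w'(t)\,\mathbb E[\Phi(\eta_t)]\,\mathrm dt.\tag{7}$$
In particular, $\langle\mathcal L\Phi\rangle\le\gamma\langle\Phi\rangle$ when $\Phi\ge0$.

### 4.1. A local bound on the Fisher information

For an integer interval $I$, let $f_I(\eta)>0$ be the mass of the configurations whose height function agrees with that of $\eta$ on $I$. A bond $x\in[1,N-1]$ is *interior* to $I$ if $[x-R,x+R]\subset I$. For such a bond set
$$s_x^I(\eta)=1-\sqrt{e^{\nabla_xU}f_I(\eta^x)/f_I(\eta)} .$$
It vanishes when $a_x=0$. If $\Phi$ and $\phi$ depend only on the heights in $I$, and $\phi$ is odd at $x$, the change of variable $\eta\mapsto\eta^x$ gives
$$\langle\Phi\,(1-s^I_x)^2\rangle=\langle e^{-\nabla_xU}\Phi(\eta^x)\rangle,\qquad\langle\phi\rangle=\langle\phi\,s_x^I\rangle.\tag{8}$$
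For $\Phi\ge0$, the quantity $\langle\Phi\,(s_x^I)^2\rangle$ is a squared Hellinger distance between two marginals, so it increases when $I$ is enlarged.

Fix integers $\ell$ and $y$, and let $I_j=[y-j,y+j]$. Let $g$ be either $g(h)=h$ or $g(h)=(4\ell-|h-h_0|)_+$ for some $h_0$. Set
$$\bar H=\frac1\ell\sum_{x=y}^{y+\ell-1}H(x),\qquad X=g(\bar H)^2 .$$
Let $E$ be the set of configurations $\eta$ such that $X$ is positive at $\eta$ or at some $\eta^x$, $1\le x<N$. Finally set
$$\mathcal N_j=H(y+j)-H(y-j),\qquad M_j=\big(\lceil g(\bar H)\rceil+\mathcal N_j\big)\mathbf 1_E,\qquad M=M_{4\ell}.$$

**Lemma 6.** *If $\ell\ge C$ and $f$ has rate $\gamma\le b/\ell$, then*
$$\sum_{|x-y|\le2\ell}\big\langle X\,(s_x^{I_{3\ell}})^2\big\rangle\le CB,\qquad B:=\big\langle M^2/\ell+b^2M^3\big\rangle ,$$
*where the sum is over bonds $x\in[1,N-1]$.*

*Proof.* Let $p=\langle\mathbf 1_E\rangle$, which we may assume positive, and let $3\ell\le j\le4\ell-R$. Note that $M_j\ge1$ on $E$. Let $U_j$ be the sum of the $V_x$ supported in $(y-j,y+j]$. Since $V$ vanishes on the empty configuration, $|U_j|\le C_0\mathcal N_j$. Define
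$$\Lambda=\log(p/f_{I_j})-U_j+C_0\mathcal N_j .$$
This is non-negative on $E$, so (7) gives
$$\langle\mathcal L(X\Lambda)\rangle\le\gamma\langle X\Lambda\rangle.\tag{9}$$

*Step 1: the size of $\Lambda$.* The number of height profiles on $I_j$ with $M_j=m\ge1$ is at most
$$C(m+\ell)\sum_{n\le m}\binom{8\ell}{n}\le e^{C\sqrt{m\ell}}.$$
So if $S=C_1\sqrt{M_j\ell}$ with $C_1$ large, the sum of $M_j^2e^{-S}$ over the profiles in $E$ is at most $1$.

Put $Z=\log_+(pe^{-S}/f_{I_j})$. Then $Z+Z^2\le2pe^{-S}/f_{I_j}$, whence $\langle M_j^2(Z+Z^2)\rangle\le2p$. On $E$ we have $\Lambda\le Z+C\sqrt{M_j\ell}$. Using $\gamma\le b/\ell$ and $2b\sqrt{M/\ell}\le1/\ell+b^2M$, we obtain
$$\gamma\langle X\Lambda\rangle+\ell^{-2}\langle M_j(1+\Lambda^2)\rangle\le CB.\tag{10}$$

*Step 2: interior bonds.* Let $x$ be interior to $I_j$, and write $s=s_x^{I_j}$. Among $\eta$ and $\eta^x$, let $X_*$ be the value of $X$ at the one where $\Lambda$ is larger, taking the smaller value of $X$ in case of a tie. Let $\Lambda_*=\min(\Lambda(\eta),\Lambda(\eta^x))$. Both are invariant under the exchange at $x$, and
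$$\nabla_x(X\Lambda)=X_*\nabla_x\Lambda+\Lambda_*\nabla_xX .$$
Since $|\nabla_xg(\bar H)|\le1/\ell$, we have
$$|\nabla_xX|\le2\sqrt{X_*}/\ell+\ell^{-2},\qquad X\le2X_*+2\ell^{-2},\qquad X_*\le4M^2 .$$
All the terms below are supported on the event $E_x=\{X(\eta)+X(\eta^x)>0\}\subset E$. By (8), $\langle s^2\mathbf 1_{E_x}\rangle\le C\langle a_x^2\mathbf 1_E\rangle$.

We have $\nabla_x\Lambda=-2\log(1-s)\ge2s$. Also $2\langle c_xX_*s\rangle=\langle c_xX_*s^2\rangle$, by (8) and detailed balance. Therefore
$$\tfrac12\langle c_x(1+ba_x)X_*\nabla_x\Lambda\rangle\ge\tfrac14\langle c_xX_*s^2\rangle-Cb^2\langle a_x^2M^2\rangle .$$
The function $c_x\Lambda_*\nabla_xX$ is odd, and $0\le\Lambda_*\le\Lambda$ on $E_x$. By (8) and Young's inequality,
$$|\langle c_x\Lambda_*\nabla_xX\rangle|\le\tfrac14\langle c_xX_*s^2\rangle+C\ell^{-2}\langle a_x^2(1+\Lambda^2)\mathbf 1_E\rangle .$$
Finally,
$$b\,|\langle c_xa_x\Lambda_*\nabla_xX\rangle|\le C\langle a_x^2(b^2M^2+\ell^{-2}\Lambda^2\mathbf 1_E)\rangle .$$
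The sum of $a_x^2$ over interior bonds is at most $2\mathcal N_j$. By (10), the interior bonds thus contribute at least $C^{-1}Y_j-CB$ to the left side of (9), where
$$Y_j=\sum_{x\text{ interior to }I_j}\big\langle X\big((s_x^{I_j})^2+b^2a_x^2\big)\big\rangle .$$

*Step 3: boundary bonds.* At most $2R$ other bonds $x$ contribute. They lie in $I_j$, are interior to $I_{j+R}$, and do not change $X$. Write $s'=s_x^{I_{j+R}}$. Applying (8) to the positive part of $\nabla_x\Lambda$, the contribution of $x$ equals
$$-\tfrac12\big\langle c_xX(\nabla_x\Lambda)_-\big[1+ba_x-(1-ba_x)(1-s')^2\big]\big\rangle\ \ge\ -C\big\langle X(\nabla_x\Lambda)_-(|s'|+b|a_x|)\big\rangle .$$
Now
$$(\nabla_x\Lambda)_-^2\le Ca_x^2\big(1+f_{I_j}(\eta^x)/f_{I_j}(\eta)\big).$$
For each sign of $a_x$, the exchange acts injectively on the profiles on $I_j$. Hence $\langle X(\nabla_x\Lambda)_-^2\rangle\le C\langle X\rangle$.

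We now use the Cauchy–Schwarz inequality and the monotonicity in $I$. Together with (9), (10) and Step 2, this gives
$$Y_j\le C_2B+C_2\langle M^2\rangle^{1/2}(Y_{j+R}-Y_j)^{1/2}.$$

*Step 4: conclusion.* Let $q_i=Y_{3\ell+iR}/(4C_2^2\langle M^2\rangle)$ for $0\le i\le\ell/R$. By (8), $q_i\le C\ell$. Suppose that $Y_{3\ell}\ge C_3B$ with $C_3$ large. Then $q_0\ge4R/\ell$ and $q_{i+1}\ge q_i+q_i^2$.

Such a sequence doubles from a value $q$ in at most $1+1/q$ steps. It therefore exceeds $C\ell$ within $\ell/(2R)+C\log\ell$ steps, which is a contradiction for large $\ell$. $\square$

### 4.2. The drift of additive functions of the height

For a smooth function $\zeta(x,h)$, a density $r$ and a real parameter $\beta$, define
$$\mathcal A_r\zeta=-b\,\sigma(r)\zeta_h-\tfrac12d(r)(\zeta_{hx}+r\zeta_{hh})+b\beta(\zeta_x+r\zeta_h).$$
Subscripts on $\zeta$ denote partial derivatives.

**Proposition 7.** *Given $A\ge1$ and $\varepsilon>0$, the following holds for all sufficiently small $b$, uniformly in $N$ and $k$. Let $f$ be an occupation measure of rate at most $Ab^2$, and let $|\beta|\le A$. Let $\zeta$ vanish unless $1/(Ab)\le x\le N-1/(Ab)$. Let $W\ge0$ be a function on $\mathbb R^2$ such that every derivative of $\zeta$ of order $i\le3$ satisfies*
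$$|\partial^i\zeta(P)|\le b^iW(P')\qquad\text{whenever }|P-P'|_\infty\le1/(Ab).$$
*Set $\Psi=\sum_x\zeta(x,H(x))$ and $\mathcal W=\sum_{x=1}^{N-1}W(x,H(x))$. Then*
$$\langle\mathcal L\Psi\rangle\le\sum_x\Big\langle\max_{r\in[0,1]}\mathcal A_r\zeta(x,H(x))\Big\rangle+\varepsilon b^2\langle\mathcal W\rangle+w(0)\mathcal W(\eta_0).$$

*Proof.* In this proof $C$ may depend on $A$. Take $F$, $J$ and $\phi=G_0-G_1$ from Lemma 4(iii). The constants in $O(\cdot)$ may also depend on these. Let $\ell=\lfloor1/(20Ab)\rfloor$, and let $r_x$ be the empirical density in $[x-n,x+n]$, where $n$ is large but independent of $b$.

*Step 1: reduction to one box.* Suppose first that $\zeta$ is supported in the box $|x-y|\le\ell$, $|h-h_0|\le\ell$, and that $|\partial^i\zeta|\le b^i$. Take $X$ and $E$ as in Lemma 6, with $g(h)=(4\ell-|h-h_0|)_+$, and let $p=\langle\mathbf 1_E\rangle$. We shall prove that
$$\langle\mathcal L\Psi\rangle\le\sum_x\langle\mathcal A_{r_x}\zeta(x,H(x))\rangle+C\varepsilon bp+O(1)\,w(0)\mathbf 1_E(\eta_0).\tag{11}$$

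This is sufficient. Indeed, split a general $\zeta$ with a smooth partition of unity indexed by $(y,h_0)\in\ell\mathbb Z^2$. Each piece satisfies $|\partial^i\zeta|\le CW_*b^i$, where $W_*$ is the infimum of $W$ within distance $10\ell$ of $(y,h_0)$. Moreover
$$W_*\mathbf 1_E\le\ell^{-1}\sum_{x=y}^{y+\ell-1}W(x,H(x))\mathbf 1_E,$$
and for given $y$ a configuration belongs to $E$ for boundedly many $h_0$. Summing (11) over the pieces gives the proposition, with $C\varepsilon$ in place of $\varepsilon$.

*Step 2: local equilibrium.* Here $M\le C\ell\mathbf 1_E$. Writing $s_x=s_x^{I_{3\ell}}$, Lemma 6 gives
$$\sum_{|x-y|\le2\ell}\langle\ell^{-2}Xs_x^2\rangle\le Cbp.\tag{12}$$
We have $\ell^{-2}X\ge1$ whenever some $(x,H(x))$ is within distance $\ell/5$ of the box.

Consider the measures on $\{0,1\}^{\mathbb Z}$ defined by
$$\mathsf m(\Phi)=\frac1{\ell^3p}\sum_{|x-y|\le2\ell}\langle X\Phi_x\rangle .$$
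Their mass is bounded, and their limit points as $b\to0$ are translation invariant. Let $\Phi$ be local and odd at $0$. Replacing $X$ by $\frac12(X(\eta)+X(\eta^x))$ changes $\mathsf m(\Phi)$ by $O(b)$ and makes the summand odd. Then (8) and (12) give $\mathsf m(\Phi)\to0$. By [Geo], every limit point is a mixture of the $\nu_r$, up to its total mass.

This has two consequences. First, $\mathsf m((J-\phi)^2)\le C\varepsilon^2$ for small $b$. Second, let $\theta$ be a function on $\mathbb R^2$ supported in the box, with $|\theta|\le Cb^2$ and gradient at most $Cb^3$. Then for a fixed local $\Phi$,
$$\Big|\sum_x\big\langle\theta(x,H(x))\,(\Phi_x-\nu_{r_x}[\Phi])\big\rangle\Big|\le\varepsilon bp,\tag{13}$$
provided that $n$ is large and then $b$ is small. To see this, average $\Phi_x$ over $[x-n,x+n]$ by summation by parts, and use the law of large numbers under $\nu_r$, which is uniform in $r$.

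*Step 3: computation.* Let $\omega_x=\zeta_h(x,m_x)$ and $\Xi=\sum_x\omega_xF_x$. Then $|\Xi|=O(1)\mathbf 1_E$, so by (7),
$$|\langle\mathcal L\Xi\rangle|=O(b^2p)+O(1)\,w(0)\mathbf 1_E(\eta_0).$$
Taylor's formula gives
$$c_x\nabla_x(\Psi-\Xi)=-\omega_xJ_x+e_x .$$
Here $e_x=O(b^2)$ depends only on heights near $x$, and vanishes unless $(x,H(x))$ is within distance $O(1)$ of the box. It is odd at $x$, because the other two terms are. Hence
$$2\langle\mathcal L(\Psi-\Xi)\rangle=\sum_x\Big[\langle(1+ba_x)e_x\rangle-\langle\omega_x(J-\phi)_x\rangle-b\langle\omega_xJ_xa_x\rangle-\langle\omega_x\phi_x\rangle\Big].$$
We treat the four sums in order.

By (8), (12) and the Cauchy–Schwarz inequality, the first is $O(b^2p)$. In the same way, the second is at most $Cb\,(\varepsilon^2\ell p)^{1/2}(bp)^{1/2}\le C\varepsilon bp$ in absolute value.

By (13) and Lemma 4(iii), the third equals $-2b\sum_x\langle\sigma(r_x)\zeta_h\rangle$, up to an error $C\varepsilon bp$.

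For the fourth, we have $\sum_x\omega_x\phi_x=\sum_x(\omega_x-\omega_{x-1})G_x$ and
$$\omega_x-\omega_{x-1}=\zeta_{hx}+\tfrac12\big(\eta(x-1)+\eta(x+1)\big)\zeta_{hh}+O(b^3).$$
By (13) and Lemma 4(iii), the fourth sum is $-\sum_x\langle d(r_x)(\zeta_{hx}+r_x\zeta_{hh})\rangle$, up to an error $C\varepsilon bp$.

Finally, the increments of $x\mapsto\zeta(x,H(x))$ sum to zero, so $\sum_x(\zeta_x+\eta(x)\zeta_h)=O(b)\mathbf 1_E$. By (13), the term containing $\beta$ contributes at most $C\varepsilon bp$ in absolute value. This proves (11). $\square$

## 5. Lower bound on the mixing time

In this section and in Sections 6.1 and 6.2, we assume only that
$$b\to0,\qquad bN/\log N\to\infty,\qquad k/N\to\alpha\in(0,1).\tag{14}$$
Note that $e^{-\delta bN}$ is then smaller than any power of $1/N$. We write $H_t$ for the height function of $\eta_t$.

**Proposition 8.** *Suppose that $H_0(\lfloor Nx\rfloor)/N\to u_0(x)$ for all $x\in[0,1]$, and let $u$ solve (1) with initial condition $u_0$. Then for all $T,\delta>0$,*
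$$\lim_{N\to\infty}\frac1{bN}\log\sup_{t\le T,\ 0\le x\le N}\mathbb P\big(|H_{Nt/b}(x)-Nu(t,x/N)|>\delta N\big)=-\infty .$$

*Proof of the lower bound in Theorem 1.* Let $t<T_\alpha$, and start with all particles on the left. By Proposition 8, $H_{Nt/b}(N-k)/N$ converges in probability to $u^\wedge(t,1-\alpha)>0$.

On the other hand, every sequence of initial conditions has a subsequence along which the rescaled heights converge, and the corresponding solution satisfies $u\le u^\wedge$. So $H_{NT_\alpha/b}(N-k)/N\to0$ in probability, uniformly in the initial condition. By stationarity, $H(N-k)/N\to0$ in probability under $\pi$. The total-variation distance at time $Nt/b$ therefore tends to $1$. $\square$

*Proof of Proposition 8.* Fix $\varepsilon>0$. Since $\sigma$ is continuous and $d$ is continuous and strictly increasing, every sufficiently large $K$ satisfies
$$|\sigma(r)-\sigma(\rho)|\le\varepsilon+\tfrac K2\big(d(r)-d(\rho)\big)(r-\rho)\qquad\text{for all }r,\rho\in[0,1].\tag{15}$$
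Let $\kappa=Kb$ and
$$u_N(t,x)=\frac1{\kappa N}\log\mathbb E\big[e^{\kappa H_{Nt/b}(\lfloor Nx\rfloor)}\big].$$
Let $\bar u(t,x)$ be the upper limit of $u_N(t',x')$ as $N\to\infty$ and $(t',x')\to(t,x)$. It is bounded and upper semicontinuous. It is non-decreasing and $1$-Lipschitz in $x$, and takes the lateral boundary values in (1).

Consider a test function $\varphi(t,x)=\varphi_1(t)+\varphi_2(x)$, smooth with bounded derivatives, with $\varphi_1$ growing linearly at infinity.

**Claim.** *Suppose that $\bar u-\varphi$ attains its maximum over $[0,\infty)\times[0,1]$ only at $(t_0,x_0)$, where $0<x_0<1$. Suppose also that this maximum exceeds $\max(u_0-\varphi(0,\cdot))$. Then $\varphi_1'(t_0)+\sigma(\varphi_2'(x_0))\le\varepsilon$.*

To prove the claim, normalize the maximum to be $0$, and note that $\rho:=\varphi_2'(x_0)\in[0,1]$. Take
$$w(t)=e^{-\kappa N\varphi_1(bt/N)},\qquad W(x,h)=e^{\kappa(h-N\varphi_2(x/N))},$$
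and let $\mathcal W$ be as in Proposition 7. Then
$$\langle\mathcal W\rangle=\sum_x\int_0^\infty e^{\kappa N(u_N-\varphi)(bt/N,\,x/N)}\,\mathrm dt .$$
The height at a given site stays constant during a unit of time with probability bounded below. So, along a subsequence realizing $\bar u(t_0,x_0)$, we have $\langle\mathcal W\rangle\ge e^{-o(bN)}$.

The contribution from outside any fixed neighbourhood of $(t_0,x_0)$ is at most $e^{-\delta'bN}$ for some $\delta'>0$. The same bound holds for $w(0)\mathcal W(\eta_0)$. Both are $o(b^2\langle\mathcal W\rangle)$.

Let $\zeta$ be $W$ times a smooth function of $x/N$ which is compactly supported in $(0,1)$ and equal to $1$ near $x_0$. By (7),
$$\langle\mathcal L\Psi\rangle=\kappa b\,(\varphi_1'(t_0)+o(1))\langle\mathcal W\rangle .$$
With $\beta=\kappa d(\rho)/(2b)$, we have for $x/N$ near $x_0$,
$$\mathcal A_r\zeta=W\Big[-\kappa b\,\sigma(r)-\tfrac{\kappa^2}2\big(d(r)-d(\rho)\big)\big(r-\varphi_2'(x/N)\big)\Big].$$
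Proposition 7, applied with a constant multiple of $W$, and (15) now give
$$\kappa b\,\varphi_1'(t_0)\le-\kappa b\,\sigma(\rho)+|\kappa|b\,\varepsilon+o(b^2).\tag{16}$$
This proves the claim.

Any smooth function touching $\bar u$ from above at an interior point can be replaced by a test function as in the claim, with the same first derivatives at that point. So $\bar u-\varepsilon t$ is a subsolution of the equation in (1).

Next, $\bar u(0,\cdot)\le u_0$. Otherwise, choose a smooth $\varphi_2\ge u_0$ which is smaller than $\bar u(0,\cdot)$ somewhere, and let $\varphi_1(t)=Lt$ with $L>\varepsilon+\max\sigma$. The maximum of $\bar u-\varphi$ is positive, so it is not attained on the lateral boundary. After a small perturbation which makes the maximizer unique, the claim gives a contradiction.

By comparison, $\bar u\le u+\varepsilon t$.

Now take $\kappa=-Kb$. Replace upper limits by lower limits and maxima by minima, and let $\varphi_1$ decrease linearly. The derivation of (16) is unchanged, and dividing by $\kappa<0$ reverses the inequality. The lower limit of $u_N$ is therefore at least $u-\varepsilon t$.

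Choose $\varepsilon T\le\delta/4$. For large $N$, Markov's inequality bounds the probability in the statement by $2e^{-K\delta bN/2}$. As $K$ is arbitrarily large, this concludes the proof. $\square$

## 6. Upper bound on the mixing time

We first show that the leftmost particle keeps up with the macroscopic profile. We then confine the disordered region to a window of size $O(b^{-1}\log N)$, and finally prove mixing from there.

### 6.1. The position of the leftmost particle

**Proposition 9.** *In the setting of Proposition 8, let $T>0$ and $z(t)=z_0+v't$, with $0\le v'<v$ and $z(T)\le1$. Assume that $\xi_1(0)\ge Nz_0$, and that $u(t,z(t))=0$ for every $t\le T$ such that $z(t)\ge0$. Then for every $\delta>0$ there is $\mathfrak c>0$ such that, for large $N$ and all $t\le T$,*
$$\mathbb P\big(\xi_1(Nt/b)\le N(z(t)-\delta)\big)\le e^{-\mathfrak cbN}.$$

We use a Lyapunov function with two parts. The first is quadratic in the height and handles the first few particles. The second is exponential and handles the heights above a small multiple of $1/b$.

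Continue $z$ after time $T$ with slope $-1$. We still have $u(t,z(t))=0$ whenever $z(t)\ge0$. We shall choose $\varepsilon$ small, then $K$ large, then $\delta'\in(0,\alpha/4)$ small. Set
$$\kappa=\varepsilon b,\qquad\vartheta=Kb,\qquad w(t)=e^{\kappa Nz(bt/N)} .$$
The corresponding occupation measure has rate $\kappa b\max(1,v)$.

Let $\psi$ be smooth and zero on $(-\infty,1]$, such that $e^{-s}\psi'(s)$ is non-decreasing and equals $1$ for $s\ge2$. Then $0\le\psi'\le\psi''$. Let $\chi$ be a smooth cutoff, equal to $1$ on $(-\infty,\delta']$ and to $0$ on $[2\delta',\infty)$. With sums over $1\le x<N$, define
$$\Psi_1=\sum_xe^{-\kappa x}H(x)^2,\qquad\Psi_2=\sum_xe^{-\kappa x}\vartheta^{-2}\psi(\vartheta H(x))\,\chi(H(x)/N).$$

We write $\mathcal B$ for any quantity bounded by $N^Ce^{3\vartheta\delta'N}$ for large $N$. We have
$$\langle e^{-\kappa x}\mathbf 1_{\{H(x)\ge\delta'N\}}\rangle\le N^C .$$
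Indeed, at times when $x\ge Nz$ the weight $w(t)e^{-\kappa x}$ is at most $1$, and at the other times Proposition 8 applies.

Consequently, all the terms below which involve heights above $\delta'N$, including those at the right wall, are of the form $\mathcal B$. The initial terms, such as $w(0)\Psi_i(\eta_0)$, are also of this form, because $\xi_1(0)\ge Nz_0$.

**Lemma 10.** *With $C$ independent of $\varepsilon$ and $K$, for large $N$,*
$$\langle\mathcal L\Psi_1\rangle\le-\kappa b(v-C\varepsilon)\langle\Psi_1\rangle+C\kappa b^2\sum_xe^{-\kappa x}\langle H(x)^3\rangle+\mathcal B .$$

**Lemma 11.** *Let $v''\in(v',v)$. If $\varepsilon$ is small and $K$ is large, then*
$$\langle\mathcal L\Psi_2\rangle\le-\kappa bv''\langle\Psi_2\rangle+o(b^2)\langle\Psi_1+\Psi_2\rangle+\mathcal B .$$

*Proof of Proposition 9.* Let $\Psi=\Psi_1+\Psi_2$. Since $s^3\le C(s^2+\psi(s))$ for $s\ge0$, the cubic term in Lemma 10 is at most $CK^{-1}\kappa b\langle\Psi\rangle+\mathcal B$. The two lemmas give
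$$\langle\mathcal L\Psi\rangle\le-\kappa b\big(v''-C\varepsilon-C/K-o(1)\big)\langle\Psi\rangle+\mathcal B .$$
On the other hand $w'\le\kappa bv'w$, so (7) gives
$$\langle\mathcal L\Psi\rangle\ge-\kappa bv'\langle\Psi\rangle-\mathcal B .$$
For small $\varepsilon$ and large $K$ we conclude that $\langle\Psi\rangle\le N^Ce^{3\vartheta\delta'N}$.

If $\xi_1(Nt/b)\le N(z(t)-\delta)$, then with probability bounded below the first particle stays in place for a unit of time. This contributes at least $C^{-1}e^{\kappa\delta N}$ to $\int w\Psi_1\,\mathrm dt$. The probability in the statement is therefore at most $N^Ce^{(3\vartheta\delta'-\kappa\delta)N}$. It remains to take $\delta'\le\varepsilon\delta/(6K)$. $\square$

*Proof of Lemma 10.* Set
$$\mathcal R=\sum_xe^{-\kappa x}\big(\kappa^2H(x)^2+\kappa b^2H(x)^3\big),\qquad\Pi=\sum_xe^{-\kappa x}\eta(x)\eta(x+1).$$
Let $Q_x$ indicate that $[x-2R,x+2R]$ contains at least two particles.

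*Step 1: Fisher information and collisions.* Use Lemma 6 with $g(h)=h$ and $\ell=\lfloor1/(\kappa\max(1,v))\rfloor$. For a bond $x$, let $y$ be the smallest multiple of $\ell$ larger than $x$, and let $s_x=s_x^{I_{3\ell}}$ for this $y$. Then $m_x\le\bar H$ and $M\le2H(y+4\ell)$. Summing over $y$ with weights $e^{-\kappa y}$, and using that $H$ is non-decreasing, we get
$$\sum_xe^{-\kappa x}\langle m_x^2s_x^2\rangle\le C\langle\mathcal R\rangle+\mathcal B.\tag{17}$$
Note that $m_x\ge1/2$ whenever $s_x\neq0$.

Let $Q_{x,j}$ indicate that $x$ and $x+j$ are occupied and that the sites between them are empty. For $2\le j\le4R$, the inequality $1\le2(1-s_x)^2+2s_x^2$ and (8) give
$$\langle Q_{x,j}\rangle\le C\langle Q_{x+1,j-1}\rangle+2\langle s_x^2\rangle .$$
Iterating and using (17), we obtain
$$\sum_xe^{-\kappa x}\langle Q_x\rangle\le C\langle\Pi+\mathcal R\rangle+\mathcal B.\tag{18}$$

*Step 2: the drift.* Let $\omega_x=e^{-\kappa x}m_x$. With $G^*$ from Lemma 4(ii), write $c_xa_x=G^*_x-G^*_{x+1}+e_x$. Then $e_x$ is odd at $x$, and $|e_x|\le CQ_x$. We have the exact identity
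$$\mathcal L\Psi_1=-\sum_x\omega_x(G^*_x-G^*_{x+1})-\sum_x\omega_xe_x-b\sum_x\omega_xc_xa_x^2 .$$
We use the following consequences of summation by parts, valid up to terms at the right wall:
$$2\sum_xe^{-\kappa x}\eta(x)\big(H(x)-\tfrac12\big)=(1-e^{-\kappa})\Psi_1,\qquad b^2\sum_xe^{-\kappa x}\eta(x)H(x)^2\le\mathcal R.\tag{19}$$

The first sum in $\mathcal L\Psi_1$ equals
$$-\sum_x(\omega_x-\omega_{x-1})G^*_x-\omega_0G_1^*+\omega_{N-1}G_N^* .$$
Here $\omega_0=\eta(1)/2$, and
$$\omega_x-\omega_{x-1}\ge e^{-\kappa x}\big(\tfrac12\eta(x+1)-2\kappa H(x)\big).$$
By (19), the mean of the first sum is therefore at most
$$-C^{-1}\langle\Pi+\eta(1)\rangle+C\langle\mathcal R\rangle+\mathcal B .$$

For the second sum, (8) and (17) give, for any $\varepsilon'>0$, the bound
$$\varepsilon'\sum_xe^{-\kappa x}\langle Q_x\rangle+(C/\varepsilon')\langle\mathcal R\rangle+\mathcal B .$$

In the third sum, consider a particle at $x\in[2,N-1]$ with $Q_x=0$. It contributes at most $-2bv\,e^{-\kappa x}(H(x)-\frac12)$ through its two adjacent bonds. All other contributions are non-positive. Using (19) and $CbH(x)\le\varepsilon'+(C^2/\varepsilon')b^2H(x)^2$, the mean of the third sum is at most
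$$-\kappa bv\langle\Psi_1\rangle+Cb\langle\eta(1)\rangle+\varepsilon'\sum_xe^{-\kappa x}\langle Q_x\rangle+(C/\varepsilon')\langle\mathcal R\rangle+\mathcal B .$$

Choose $\varepsilon'$ small, depending only on $(V,c)$. By (18), the term $-C^{-1}\langle\Pi\rangle$ absorbs the collision terms, up to $C\langle\mathcal R\rangle+\mathcal B$. The term $-C^{-1}\langle\eta(1)\rangle$ absorbs $Cb\langle\eta(1)\rangle$. This leaves
$$\langle\mathcal L\Psi_1\rangle\le-\kappa bv\langle\Psi_1\rangle+C\langle\mathcal R\rangle+\mathcal B,$$
which is the lemma. $\square$

*Proof of Lemma 11.* Let $\zeta(x,h)=e^{-\kappa x}\vartheta^{-2}\psi(\vartheta h)\chi(h/N)$. If $1/\vartheta\le H(x)\le2\delta'N$, then $x\ge1/\vartheta$ and $N-x\ge\alpha N/4$. So we can cut $\zeta$ off smoothly within distance $1/(2\vartheta)$ of the walls, without changing it near any point $(x,H(x))$.

Proposition 7 then applies with $\beta=v''$, with $A$ depending on $K$, and with
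$$W=C_K\,\vartheta^{-2}e^{\vartheta h-\kappa x}\mathbf 1_{\{1/(2\vartheta)\le h\le3\delta'N\}}.$$
This weight satisfies $\langle\mathcal W\rangle\le C'_K\langle\Psi_1+\Psi_2\rangle+\mathcal B$.

For $h<\delta'N$, evaluating $\psi'$ and $\psi''$ at $\vartheta h$, we find
$$\mathcal A_r\zeta+\kappa bv''\zeta=\frac{e^{-\kappa x}}K\Big[\Big(v''r-\sigma(r)+\frac\varepsilon2d(r)\Big)\psi'-\frac K2\,r\,d(r)\,\psi''\Big].$$
Recall that $\sigma(r)\sim vr$ and $d(r)\le Cr$. For small $\varepsilon$, the coefficient of $\psi'$ is thus non-positive on some interval $[0,r_0]$. For $r\ge r_0$, the bracket is non-positive when $K$ is large, since $\psi'\le\psi''$. Hence $\max_r\mathcal A_r\zeta\le-\kappa bv''\zeta$ for $h<\delta'N$, and the lemma follows. $\square$

### 6.2. Confinement

Let $D(\eta)$ be the smallest $n\ge0$ such that all sites $x\le N-k-n$ are empty and all sites $x>N-k+n$ are occupied. A single jump changes $D$ by at most one.

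**Proposition 12.** *Assume (14). There is $C_1$ such that the following holds with $n_0=\lceil C_1b^{-1}\log N\rceil$. For every $\delta>0$, all large $N$, every initial condition and every $t\ge(T_\alpha+\delta)N/b$,*
$$\mathbb P(D(\eta_t)>n_0)\le N^{-20}.$$

*Proof. Step 1: confinement on the macroscopic scale.* We show that for every $\delta>0$ there is $\mathfrak c>0$ such that, for large $N$,
$$\max_{\eta_0}\mathbb P\big(D(\eta_{NT_\alpha/b})>\delta N\big)\le e^{-\mathfrak cbN}.\tag{20}$$
Arguing along subsequences, we may assume that the rescaled initial heights converge. Since $u\le u^\wedge$, Lemma 5 shows that the line
$$z(t)=1-\alpha-vT_\alpha+v't$$
satisfies the assumptions of Proposition 9 with $T=T_\alpha$. Its endpoint $z(T_\alpha)$ is arbitrarily close to $1-\alpha$ when $v'$ is close to $v$. This controls the leftmost particle. The rightmost empty site is controlled by symmetry.

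*Step 2: halving the width.* There are constants $C_1,\mathfrak c,b_1>0$ with the following property. Suppose that $b\le b_1$, that $bn\ge C_1\log n$, and that $4\le2n\le\min(k,N-k)$. If $D(\eta_0)\le n$, then
$$\mathbb P\big(D(\eta_{4T_{1/2}n/b})>n/2\big)\le e^{-\mathfrak cbn}.\tag{21}$$

It is enough to prove such a bound along any sequence with $b\to0$ and $bn/\log n\to\infty$. Consider the chain restricted to the $4n$ sites centred at $N-k$. It is a copy of our model with $4n$ sites and $2n$ particles. It can be coupled with the original chain so that the two agree until $D$ reaches $2n$.

By (20) with $\delta=1/8$, the restricted chain satisfies (21). Proposition 9 with $z\equiv1/4$, together with symmetry, shows that at each fixed time up to $4(T_{1/2}+1)n/b$ its width exceeds $3n/2$ with probability at most $e^{-\mathfrak cbn}$.

If the width reaches $2n$, it stays there for a unit of time with probability bounded below. Integrating over time, the probability that this happens before time $4T_{1/2}n/b$ is at most $C(n/b)e^{-\mathfrak cbn}$. This proves (21), with a smaller $\mathfrak c$.

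*Step 3: iteration.* Let $n_j=2^jn_0$, and let $j_*$ be the first index with $n_{j_*}\ge\delta N$, where $\delta$ is small. Apply (20), and then (21) for $n=n_{j_*},\dots,n_1$.

The total time is at most $(T_\alpha+16T_{1/2}\delta)N/b$. If $C_1$ is large enough, the total failure probability is at most $N^{-20}$. As the bound is uniform in the initial condition, the Markov property extends it to all later times. Since $\delta$ is arbitrary, the proposition follows. $\square$

### 6.3. From confinement to mixing

Let $\mathcal E(g)=-\pi[g\mathcal Lg]$, and let $\mathrm{Ent}_\pi(h)=\pi[h\log h]-\pi[h]\log\pi[h]$.

**Lemma 13.** *Let $b\le1/2$, $bn\ge\log N$ and $n<\min(k,N-k)$. Set $\Omega'=\{D\le n\}$. Every function $g$ vanishing outside $\Omega'$ satisfies*
$$\pi(\Omega')\,\mathrm{Ent}_{\pi(\cdot|\Omega')}(g^2)\le Cbn^3\,\mathcal E(g).$$

*Proof of the upper bound in Theorem 1.* Take $n=n_0+1$, and let $L=Cbn^3=O(b^{-2}\log^3N)$ be the constant of Lemma 13. Let $h_t$ be the density of the law of $\eta_t$ with respect to $\pi$. Always $\log h_t\le CN^2$.

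For $t\ge t_1=(T_\alpha+\delta)N/b$, Proposition 12 gives $\mathbb P(D(\eta_t)\ge n)\le N^{-20}$. Letting $t\to\infty$, the same bound holds under $\pi$. Take $g=\sqrt{h_t}\,\mathbf 1_{\Omega'}$. Then
$$\mathcal E(g)\le\mathcal E(\sqrt{h_t})+CN^{-19},\qquad\mathrm{Ent}_\pi(h_t)\le\pi(\Omega')\,\mathrm{Ent}_{\pi(\cdot|\Omega')}(g^2)+CN^{-18}.$$
Since $L\le N^3$, Lemma 13 gives, for $t\ge t_1$,
$$\frac{\mathrm d}{\mathrm dt}\mathrm{Ent}_\pi(h_t)\le-4\mathcal E(\sqrt{h_t})\le-\frac4L\big(\mathrm{Ent}_\pi(h_t)-N^{-10}\big).$$
At time $t_1+L\log N$ the entropy is therefore $O(N^{-2})$. By Pinsker's inequality, the total-variation distance tends to $0$, uniformly in the initial condition. By (2), $L\log N=o(N/b)$. As $\delta$ is arbitrary, this completes the proof of Theorem 1. $\square$

*Proof of Lemma 13.* Let $\chi_i=\xi_{i+1}-\xi_i-1$ be the spacings, with $\xi_{k+1}=N+1$. The set $\Omega'$ is described by $\chi_i=0$ for $i>n$ and $\sum_i\chi_i\le n$. We remove the left wall and consider the probability measure on $\mathbb Z_+^n$ given by
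$$\hat\pi(\chi)\propto e^{-U}\prod_{i=1}^n\lambda^{-i\chi_i}.$$
It is proportional to $\pi$ on $\{\sum_i\chi_i\le n+1\}$.

Assign each non-zero term $V_y$ to the leftmost particle in its support. This writes $U$ as a sum of uniformly bounded functions of $(\chi_{i-1},\dots,\chi_{i+R})$. Thus $\hat\pi$ is a product measure perturbed by a bounded one-dimensional interaction of finite range, with no conservation law.

*Step 1: tensorization.* Writing $\mathrm{Ent}_i$ for the conditional entropy in the variable $\chi_i$, we claim that
$$\mathrm{Ent}_{\hat\pi}(g^2)\le C\sum_i\hat\pi[\mathrm{Ent}_i(g^2)].\tag{22}$$
This follows from the usual bisection argument. Let $C(m)$ be the best constant for intervals of at most $m$ variables, with any boundary condition. It is bounded in terms of $m$ and $V$, by bounded perturbation of a product measure.

Cover an interval of length $m$ by two intervals of length at most $2m/3$, which overlap on about $\sqrt m$ variables. By Doeblin's argument, the variables in their two complements have joint density $1+O(e^{-\mathfrak c\sqrt m})$ with respect to the product of their marginals. Cesi's lemma [Ces, Proposition 2.1] then bounds the entropy by $1+O(e^{-\mathfrak c\sqrt m})$ times the sum of the mean conditional entropies in the two intervals.

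Averaging over order $\sqrt m$ disjoint positions of the overlap gives $C(m)\le(1+Cm^{-1/2})\,C(\lfloor2m/3\rfloor)$ for large $m$. Hence $C(m)$ is bounded.

*Step 2: one spacing.* Let $\mathsf p(j)=(1-e^{-\beta})e^{-\beta j}$ on $\mathbb Z_+$, with median $j_0$. By the discrete Hardy criterion [Mic], the inequality
$$\mathrm{Ent}_{\mathsf p}(g^2)\le C'\sum_{j\ge1}\mathsf q(j)\big(g(j)-g(j-1)\big)^2$$
holds with $C'$ equal to a universal constant times the larger of
$$\sup_{x>j_0}\ \mathsf p[x,\infty)\,\log\frac1{\mathsf p[x,\infty)}\ \sum_{j=j_0+1}^x\frac1{\mathsf q(j)}$$
and the analogous quantity to the left of $j_0$.

Take $\mathsf q(j)=\mathsf p(j)(1+\beta j)(1+\beta^{-2})$. Then $\sum_{j\le x}1/\mathsf q(j)\le Ce^{\beta x}/(1+\beta x)$, and $\beta j_0\le\log2$. So both quantities are bounded uniformly in $\beta>0$.

The conditional law of $\chi_i$ is a bounded perturbation of $\mathsf p$ with $\beta=i\log\lambda\asymp bi$. Writing $\mathbf e_i$ for the $i$-th unit vector, (22) yields
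$$\mathrm{Ent}_{\hat\pi}(g^2)\le C\sum_{i=1}^n\hat\pi\Big[\mathbf 1_{\{\chi_i\ge1\}}(1+bi\chi_i)\big(1+(bi)^{-2}\big)\big(g(\chi-\mathbf e_i)-g(\chi)\big)^2\Big].$$

*Step 3: paths.* To pass from $\chi$ to $\chi-\mathbf e_i$, move the particles $i,i-1,\dots,1$ in turn one step to the right. Just before particle $j$ moves, the configuration is $\chi'=\chi-\mathbf e_i+\mathbf e_j$. It satisfies $\hat\pi(\chi')\ge C^{-1}\hat\pi(\chi)$ and $\chi_i\le\chi_i'+1$, and it determines $\chi$ once $i$ and $j$ are given.

Apply the Cauchy–Schwarz inequality along these paths. Only moves with an endpoint in $\Omega'$ contribute. These are transitions of our chain, and they satisfy $\sum_i\chi'_i\le n+1$. Each of them receives a total weight at most
$$C\sum_{i=1}^ni\,\big(1+bi(\chi'_i+1)\big)\big(1+(bi)^{-2}\big)\le C\Big(n^2+\frac{\log n}{b^2}+bn^3+\frac nb\Big)\le Cbn^3 .$$
Finally, $\hat\pi(\Omega')\,\mathrm{Ent}_{\hat\pi(\cdot|\Omega')}(g^2)\le\mathrm{Ent}_{\hat\pi}(g^2)$. Multiplying by $\pi(\Omega')/\hat\pi(\Omega')$ gives the lemma. $\square$
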